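\documentclass[leqno,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fv}{\mathfrak v}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sq}[1]{[\![#1]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\title{Enumeration of associative cycles in twisted connected sum $G_2$-manifolds}
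\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all associative cycles, with arbitrary singularities and multiplicities, in certain homology classes of compact $G_2$-manifolds and in all their multiples. The manifolds are twisted connected sums whose halves carry families of asymptotically cylindrical associative solid tori, with limits forming two Lagrangian surfaces in a $K3$ surface. Under an explicit inequality on the two Calabi--Yau metrics, the cycles are exactly the non-negative combinations of rigid $3$-spheres indexed by the transverse intersection points of these surfaces. We verify the inequality for Kovalev--Lee blocks with small exceptional divisors. This gives a compact manifold with holonomy $G_2$ and an associative sphere $P$ such that, for every $k\geq1$, the only associative cycle homologous to $kP$ is $kP$. Without the inequality, the same enumeration holds after a tamed deformation of the $G_2$-structure.
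\end{abstract}

\section{Introduction}

The enumerative theories proposed by Joyce \cite{Joy18} and by Doan and Walpuski \cite{DW19}, as well as the count of $G_2$-instantons envisaged by Donaldson and Segal \cite{DS11}, require knowledge of \emph{all} associative submanifolds in a homology class of a compact $G_2$-manifold. Joyce singles out two serious difficulties: the singularities of associative currents are not understood, and neither are sequences that converge to a multiple cover. Many associative submanifolds of compact manifolds with holonomy $G_2$ have been constructed, for instance in \cite{Joy00,CHNP15,Ber22,DPW23}. These constructions do not show that anything found is the whole answer. To our knowledge, the associative cycles have not been determined in any homology class of such a manifold that contains a non-zero one.

Twisted connected sums \cite{Kov03,CHNP15} are the natural place to try. Bera \cite{Ber25} developed the deformation theory of asymptotically cylindrical (ACyl) associative submanifolds and observed that, under suitable hypotheses, their moduli space is immersed as a Lagrangian in the moduli space of holomorphic curves in the cross section. His gluing theorem \cite{Ber22} turns a transverse intersection point of the two Lagrangians into a closed rigid associative. He suggested that this is part of an Atiyah--Floer correspondence \cite[Section 5]{Ber25}, and he posed the problem of uniqueness of the glued submanifold within its homology class \cite[Section 1]{Ber22}. What is missing is the converse of gluing: that every associative in the class arises in this way.

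This article proves the converse for the classes swept out by the lines of a ruled divisor in each building block, and for all their multiples at once. Such divisors are present in blocks obtained from Fano $3$-folds and in the blocks of Kovalev and Lee \cite{KL11}. The two Lagrangians are the base curves $B_\pm$ of the rulings, lying in the common $K3$ surface, and we assume that they are transverse. To each block we attach a number $M_\pm\geq1$, its width, which compares the Ricci-flat metric with a semipositive form that vanishes on the lines. Theorem \ref{thm main} and Corollary \ref{cor torsion free} say the following. If
\[M_+M_-<16\]
and the neck is long, then the torsion-free $G_2$-structure has one rigid associative $3$-sphere $P_x$ for each $x\in B_+\cap B_-$, and every associative cycle with class in the span of the line classes equals $\sum_x k_xP_x$ with $k_x\geq0$. No regularity, integrality or bound on the mass of the cycle is assumed. The conclusion persists for all nearby $G_2$-structures.

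Theorem \ref{thm KL} shows that every Kovalev--Lee block has metrics of width less than $4$. In Theorem \ref{thm example} we deduce that \emph{there is a compact $7$-manifold with holonomy $G_2$ containing an associative $3$-sphere $P$ such that, for every $k\geq1$, the only associative cycle homologous to $kP$ is $kP$}. For blocks of arbitrary width, Theorem \ref{thm tamed} gives the same enumeration after a deformation of the torsion-free structure through tamed structures with fixed taming class. These are the deformations under which Joyce's counts are conjectured to be invariant.

The proof uses no regularity theory and no compactness theorem. We construct a closed $3$-form $\alpha$ which is non-negative on every associative plane and vanishes only on the tangent planes of the spheres $P_x$. It plays the role of a nef class supporting a face of the cone of curves in algebraic geometry. Each half of the manifold contributes a form whose negative part is controlled by a form from the other half, and this is where the constant $16$ comes from. An exact term spread along the neck then cuts the zero set down from $B_+$ and $B_-$ to their intersection.

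Using a second closed form to constrain calibrated cycles is a classical device \cite{HL82}, and forms that are non-negative on calibrated planes are studied systematically in \cite{HL09}. The existence of the spheres $P_x$ is a case of the gluing theorem of \cite{Ber22}; we recover it from the positivity of $\alpha$. Earlier uniqueness results are local, such as that of Tsai and Wang \cite{TW20} for strongly stable minimal submanifolds, or concern non-compact models with symmetry \cite{BEL24}. Our statement about multiples is a global form of the super-rigidity considered for holomorphic curves in \cite{BP01}. We do not compute orientations or a Floer differential, and we do not know whether the torsion-free statement holds for blocks of large width.

\paragraph{Convention.} Fix a smooth function $\chi\colon\R\to[0,1]$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$, and put $\chi_T=\chi(\cdot-T)$. All circles have length $2\pi$. The constants $c,C,\delta>0$, and those implicit in $\lesssim$ and $\asymp$, may change from line to line. They never depend on the neck length $T$. In Section \ref{sec KL} they do not depend on the parameter $\eta$ unless we say so.

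\section{Preliminaries}

\subsection{Associative cycles}

A $G_2$-structure on an oriented $7$-manifold $Y$ is determined by its $3$-form $\phi$, and equally by its $4$-form $\psi=*\phi$. We identify an oriented $3$-plane with a unit simple $3$-vector $\xi$. It is \textbf{associative} if $\phi(\xi)=1$. Up to orientation, this is equivalent to the vanishing of the covector $v\mapsto(\iota_v\psi)(\xi)$. The length of this covector is comparable to the distance from $\pm\xi$ to the set of associative planes \cite{HL82}. A closed $3$-form \textbf{tames} $\psi$ if it is positive on all associative planes. A closed associative submanifold is \textbf{rigid} if its deformation operator, the Fueter operator, is invertible.

\begin{definition}
An \textbf{associative cycle} in a compact $(Y,\psi)$ is a closed $3$-current $S=\xi\,\|S\|$ of finite mass such that $\xi$ is associative $\|S\|$-almost everywhere.
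\end{definition}

This includes closed immersed associative submanifolds, their branched covers, and all associative integral currents without boundary.

\subsection{Forms vanishing to second order}

Let $P\subset Y$ be a $3$-dimensional oriented submanifold, locally given by $u_1=\dots=u_4=0$.

\begin{definition}
A differential form \textbf{vanishes to second order} along $P$ if locally it lies in the ideal generated by the $u_iu_j$, $u_i\,du_j$ and $du_i\wedge du_j$.
\end{definition}

This property is preserved by $d$ and by contraction with vector fields tangent to $P$. Up to orientation, $P$ is associative if and only if $\psi$ vanishes to second order along $P$.

Let $D(\xi)$ be the distance, in the Grassmann bundle, from $\xi$ to the set of oriented tangent planes of $P$, truncated at $1$. If $P$ is empty, put $D=1$. A $3$-form $\alpha$ vanishing to second order along $P$ defines a function on the Grassmann bundle with
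\begin{equation}\label{eq second order}
|\alpha(\xi)|\lesssim\|\alpha\|_{C^2}D(\xi)^2,\qquad|\nabla\alpha(\xi)|\lesssim\|\alpha\|_{C^2}D(\xi).
\end{equation}

\begin{lemma}\label{lem stability}
Let $\psi_0,\psi_1$ be $G_2$-structures on an open subset of $Y$ for both of which $P$ is associative, and let $\alpha$ vanish to second order along $P$. Suppose that $\alpha\geq aD^2$ on $\psi_0$-associative planes, where $0<a\leq1$. If $\epsilon=\|\psi_1-\psi_0\|_{C^1}$ is small, then $\alpha\geq(a/2-C\epsilon)D^2$ on $\psi_1$-associative planes. The constant $C$ depends only on $\|\alpha\|_{C^2}$ and on local bounds for the geometry of $\psi_0$ and $P$.
\end{lemma}

\begin{proof}
Let $\xi$ be $\psi_1$-associative. The covector $\iota_\bullet\psi_0(\xi)=\iota_\bullet(\psi_0-\psi_1)(\xi)$ has length $\lesssim\epsilon D(\xi)$, since $\iota_\bullet(\psi_0-\psi_1)$ vanishes on the tangent planes of $P$. So there is a $\psi_0$-associative plane $\xi'$ at the same point, at distance $\lesssim\epsilon D(\xi)$ from $\xi$. By \eqref{eq second order}, $\alpha(\xi)\geq\alpha(\xi')-C\epsilon D(\xi)^2$, and $D(\xi')^2\geq D(\xi)^2/2$.
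\end{proof}

\subsection{Ruled blocks}

Let $Z$ be a compact complex $3$-fold with a holomorphic map $\ff\colon Z\to\PP^1$ whose fibre $X=\ff^{-1}(\infty)$ is a smooth reduced $K3$ surface. Put $V=Z\setminus X$ and write $\ff=e^{t+is}$. A smooth trivialization of $\ff$ near $X$ identifies the end of $V$ with $[t_0,\infty)\times S^1\times X$, where $t_0\geq1$. A Calabi--Yau structure $(\omega,\Omega)$ on $V$ is \textbf{ACyl} if, for some hyperk\"ahler structure $(\omega_1,\omega_2,\omega_3)$ on $X$,
\[
\omega-(dt\wedge ds+\omega_1)=O(e^{-\delta t}),\qquad\Omega-(ds-i\,dt)\wedge(\omega_2+i\omega_3)=O(e^{-\delta t})
\]
with all derivatives. Two trivializations differ by $O(e^{-t})$, so the choice does not matter.

\begin{definition}\label{def ruled}
A \textbf{ruled block} consists of $(Z,\ff,\omega,\Omega)$ as above, together with the following data.
\begin{itemize}
\item A smooth surface $E\subset Z$ and a holomorphic $\PP^1$-bundle $E\to B$ over a possibly disconnected curve, whose fibres $\ell_b$ are mapped isomorphically to $\PP^1$ by $\ff$. We call these fibres \textbf{lines} and identify $B$ with $E\cap X$.
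\item A smooth closed real $(1,1)$-form $\kappa$ on $Z$ with $\kappa|_X=\omega_1$, which is positive on $Z\setminus E$ and restricts to zero on each line. Near $E$ we require
\begin{equation}\label{eq kappa lower}
|\cdot|_\kappa^2\gtrsim|dv|^2+|v|^2|dz|^2+|dy|^2
\end{equation}
in holomorphic coordinates $(z,v,y)$ in which $E=\{v=0\}$ and $y$ is the projection to $B$.
\end{itemize}
Here $|u|_\kappa^2=\kappa(u,Ju)$. The \textbf{width} of the block is the least $M$ such that $\kappa\leq M\omega$ on $V$.
\end{definition}

The width is finite and at least $1$, because $\kappa-\omega_1=O(e^{-t})$. We always choose the trivialization so that $\ell_b$ corresponds to $[t_0,\infty)\times S^1\times\{b\}$ on the end.

\begin{example}\label{eg Fano}
Let $\pi\colon Z\to W$ be the blow-up of a Fano $3$-fold along the smooth base curve $B$ of an anticanonical pencil, and let $E$ be the exceptional divisor. Suppose that $[\omega_1]$ is the restriction to $X$ of a K\"ahler class on $W$, as in the matching procedure of \cite{CHNP15}. Then $V$ has an ACyl Calabi--Yau structure \cite[Theorem D]{HHN15}. A K\"ahler form on a complex submanifold, in the restriction of a K\"ahler class, extends to a K\"ahler form in that class \cite[Proposition 2.1]{CGZ13}. If $\omega_W$ is such an extension of $\omega_1$, then $\kappa=\pi^*\omega_W$ makes $Z$ a ruled block.
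\end{example}

For $L\geq1$ consider the torsion-free $G_2$-structure on $S^1\times V$ given by
\begin{equation}\label{eq phi L}
\phi_L=L\,d\theta\wedge\omega+\Re\Omega,\qquad\psi_L=\tfrac12\omega^2-L\,d\theta\wedge\Im\Omega.
\end{equation}
Each $S^1\times(\ell_b\cap V)$ is an ACyl associative solid torus. The forms $\psi_L$, $\Re\Omega$ and $\kappa$ vanish to second order along it. For $\Re\Omega$ this holds because $\Omega$ is a multiple of $dz\wedge dv\wedge dy$. For $\kappa$ it follows from semipositivity: $\kappa_{z\bar z}$ is non-negative and zero on $E$, hence $O(|v|^2)$, and $\kappa_{z\bar v},\kappa_{z\bar y}$ are zero on $E$.

Let $\gamma$ be a closed form on $S^1\times V$ that converges exponentially, with all derivatives, to a translation invariant form $\gamma^\infty$. On the end, $\gamma-\gamma^\infty=d\sigma$ with $\sigma=-\int_t^\infty\iota_{\partial_t}(\gamma-\gamma^\infty)\,dt$. The \textbf{truncation} of $\gamma$ is
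\[\gamma^T=\gamma-d(\chi_{T-2}\,\sigma).\]
It equals $\gamma$ for $t\leq T-2$ and $\gamma^\infty$ for $t\geq T-1$. If $\gamma$ vanishes to second order along one of the solid tori, then so do $\gamma^\infty$, $\sigma$ and $\gamma^T$.

\subsection{Twisted connected sums}

Two ruled blocks $Z_\pm$ form a \textbf{matching pair} if their $K3$ surfaces are identified with one manifold $X$ in such a way that the hyperk\"ahler structures are $(\omega_1,\omega_2,\omega_3)$ and $(\omega_2,\omega_1,-\omega_3)$ respectively. The manifold $Y_T$ is obtained by gluing the subsets $\{t_\pm\leq T+2\}$ of $S^1\times V_\pm$ by the identity of $X$ and
\[
\theta=\theta_+=s_-,\qquad s=s_+=\theta_-,\qquad t=t_+=2T-t_-.
\]
On both sides the limit of \eqref{eq phi L} for $L=1$ is
\[
\phi^\infty=\fv+d\theta\wedge\omega_1+ds\wedge\omega_2+dt\wedge\omega_3,\qquad\fv=d\theta\wedge dt\wedge ds.
\]
So the truncations of the two $3$-forms fit together to a closed form $\hat\phi_T$ on $Y_T$.

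\begin{theorem}[{\cite[Theorem 5.34]{Kov03}, \cite[Theorem 3.12]{CHNP15}}]\label{thm Kovalev}
For large $T$ there is a torsion-free $G_2$-structure $\phi_T$ on $Y_T$ with $[\phi_T]=[\hat\phi_T]$ and $\|\phi_T-\hat\phi_T\|_{C^k}=O(e^{-\delta T})$ for every $k$.
\end{theorem}

\begin{definition}\label{def psi TL}
For $L\geq1$ let $\psi_{T,L}$ be the $4$-form on $Y_T$ which equals the truncation of $\psi_L$ on each half $\{t_\pm\leq T-1\}$ and is given on $\{|t-T|\leq1\}$ by
\begin{equation}\label{eq middle}
\vol_X+A_-\,dt\wedge ds\wedge\omega_1+A_+\,d\theta\wedge dt\wedge\omega_2-L\,d\theta\wedge ds\wedge\omega_3.
\end{equation}
Here $A_-=L^{\chi(t-T+1/2)}$ and $A_+=L/A_-$.
\end{definition}

The form $\psi_{T,L}$ is closed, and it is a $G_2$-structure for large $T$. At each point, \eqref{eq middle} is the standard product structure for the orthonormal coframe
\begin{equation}\label{eq coframe}
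e^1=A_+\,d\theta,\qquad e^2=A_-\,ds,\qquad e^3=dt.
\end{equation}
By Theorem \ref{thm Kovalev}, $*\phi_T-\psi_{T,1}=O(e^{-\delta T})$ in every $C^k$.

For $x\in B_+\cap B_-$ the two solid tori over $x$ fit together to a $3$-sphere $P^0_x\subset Y_T$. It is associative for $\psi_{T,L}$, because $\psi_{T,L}$ vanishes to second order along it.

More generally, let $B_+^i$ and $B_-^j$ be components of $B_+$ and $B_-$. Choose a path in $X$ from $b_+\in B^i_+$ to $b_-\in B^j_-$. Cut the solid tori over $b_\pm$ at $t=T$, and join them by the product of $T^2\times\{T\}$ with this path. Since $X$ is simply connected, the class $\beta_{ij}\in H_3(Y_T;\Z)$ of this cycle is independent of the choices. We call the $\beta_{ij}$ the \textbf{line classes}. If $x\in B_+^i\cap B_-^j$, then $[P^0_x]=\beta_{ij}$. Every line class has intersection number $1$ with a suitably oriented copy of $X$ in the neck.

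\section{Non-negative $3$-forms on ACyl $G_2$-manifolds}

Fix a ruled block of width $M$ and the structure \eqref{eq phi L}, and put $e=\partial_\theta/L$. For an associative plane $\xi$ with orthonormal basis $u_1,u_2,u_3$, define
\[\fe(\xi)=|e^\perp|^2+\sum_{i=1}^3|u_i|^2_\kappa,\]
where $e^\perp$ is the component of $e$ normal to $\xi$. Thus $\fe$ vanishes exactly on the tangent planes of the solid tori.

\begin{prop}\label{prop pointwise}
If $a>0$ and $b>aM/(4L)$, then $(a\,d\theta\wedge\kappa+b\Re\Omega)(\xi)\gtrsim\fe(\xi)$ for all associative planes $\xi$.
\end{prop}

\begin{proof}
Choose orthonormal $u_1,u_2\in\xi$ orthogonal to $e$ and put $u_3=u_1\times u_2$. Order them so that $\lambda=\langle u_3,e\rangle=\omega(u_1,u_2)\geq0$. Then
\[|e^\perp|^2=1-\lambda^2,\qquad\Re\Omega(\xi)=1-\lambda^2,\qquad(L\,d\theta\wedge\kappa)(\xi)=\lambda\,\kappa(u_1,u_2).\]
Write $u_1=p+m$ and $u_2=J(p-m)$. Then $|p|^2=(1+\lambda)/2$ and $|m|^2=(1-\lambda)/2$. Since $\kappa$ has type $(1,1)$, we have $\kappa(u_1,u_2)=|p|_\kappa^2-|m|_\kappa^2$. Now $\lambda(1-\lambda)/2\leq(1-\lambda^2)/4$, and therefore
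\[
(a\,d\theta\wedge\kappa+b\Re\Omega)(\xi)\geq\frac aL\lambda|p|_\kappa^2+\Big(b-\frac{aM}{4L}\Big)(1-\lambda^2).
\]
The right-hand side controls $1-\lambda^2$, $|m|^2$ and $|p|^2_\kappa\leq\lambda|p|_\kappa^2+M(1-\lambda)$. Hence it controls $|u_1|_\kappa^2$ and $|u_2|_\kappa^2$. It also controls $|u_3|^2_\kappa$, because the component of $u_3$ along $V$ has squared length $1-\lambda^2$.
\end{proof}

Choose a positive function $\mu(t)$ with $\mu=e^{2t}$ for $t\leq0$, $\mu=1$ for $t\geq1$ and $\int_{-\infty}^1\mu=1$. Put $N(t)=\int_{-\infty}^t\mu$, so that $N(t)=t$ for $t\geq1$. The form $N\,ds$ is the pull-back by $\ff$ of a smooth $1$-form on $\C$, whose differential is an area form. We extend $\fv$ from the neck to $S^1\times V$ by
\[\fv=d\theta\wedge d(N\,ds).\]

\begin{lemma}\label{lem control}
The following hold for associative planes $\xi$ in $S^1\times V$.
\begin{enumerate}
\item[(i)] If $\Phi\colon Z\to\R^k$ is smooth and constant on each line, then $\big|d\Phi|_\xi\big|^2\lesssim\fe(\xi)$.
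\item[(ii)] Over each compact subset of $V$, $\operatorname{dist}(\cdot,E)^2\lesssim\fe(\xi)$.
\item[(iii)] $\fv(\xi)\geq c-C\fe(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $E$ the derivatives of $\Phi$ in the $z$-direction are $O(|v|)$. By \eqref{eq kappa lower} and compactness of $Z$ we get $|d\Phi(u)|\lesssim|u|_\kappa$, which proves (i). Part (ii) follows from \eqref{eq kappa lower}, since $\xi$ contains a unit vector tangent to $V$.

Every smooth map $X\to\R^k$ extends to a map as in (i) which depends only on the $X$-coordinate on the end: prescribe it on $E$ through the projection to $B$, and use a partition of unity. Applying (i) to an embedding of $X$ shows that, on the end, $\fe(\xi)$ controls the square of the projection of $\xi$ to $TX$. Suppose now that $\fe(\xi_j)\to0$. A subsequence converges either to a tangent plane of one of the solid tori or, after translation, to a tangent plane of $\R\times T^2\times\{x\}$. The form $\fv$ is positive on both kinds of plane. Since $\fv$ is bounded, (iii) follows.
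\end{proof}

We also need the corresponding statement in the middle of the neck. Consider the product structure with a coframe \eqref{eq coframe}. Let $\tau(\xi)$ be the norm of the projection of an associative plane $\xi$ to $TX$. Let $\mathcal C$ be the set of $(c_1,c_2,c_3)\in\R^3$ such that $\sum_i c_i\,e^i\wedge\omega_i\gtrsim\tau^2$ on associative planes.

\begin{lemma}\label{lem cone}
The set $\mathcal C$ is an open convex cone. It contains $(c_1,c_2,\max\{c_1,c_2\})$ for all $c_1,c_2>0$. It also contains $(a,b,b)$ and $(b,a,b)$ whenever $b>a/4>0$.
\end{lemma}

\begin{proof}
Each $e^i\wedge\omega_i$ is $O(\tau^2)$, so $\mathcal C$ is open, and it is clearly a convex cone. The last claim is Proposition \ref{prop pointwise} for the cylinder, with $\kappa=\omega_1$ and $M=L=1$, and its counterpart with the two circles exchanged. In particular $(1,1,1)\in\mathcal C$, and $(1,0,1)$ and $(0,1,1)$ lie in the closure of $\mathcal C$. The second claim follows.
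\end{proof}

\section{Ruled blocks of width less than four}\label{sec KL}

Let $X$ be a hyperk\"ahler $K3$ surface. Let $\iota$ be an involution of $X$ with
\[\iota^*(\omega_1,\omega_2,\omega_3)=(\omega_1,-\omega_2,-\omega_3)\]
and with non-empty fixed curve $B$. We use the complex structure with K\"ahler form $\omega_1$. The quotient $S=X/\iota$ is a smooth surface.

Let $\zeta$ be the coordinate on the cylinder $\C/2\pi i\Z$, which we compactify to $\PP^1$. The \textbf{Kovalev--Lee block} $Z$ is the blow-up of the quotient of $\PP^1\times X$ by $(\zeta,x)\mapsto(-\zeta,\iota x)$ along its singular curves $\{0,\pi i\}\times B$ \cite{KL11}. Put $\ff=2\cosh\zeta$, and let $E$ be the proper transform of $\PP^1\times B$. If $(y,w)$ are local coordinates on $X$ with $\iota(y,w)=(y,-w)$, then $(y,w^2)$ are coordinates on $S$. Near $\zeta=0$ the block is covered by the charts
\begin{equation}\label{eq charts}
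(\zeta^2,\ v=w/\zeta,\ y)\qquad\text{and}\qquad(w^2,\ v'=\zeta/w,\ y).
\end{equation}
Everything said about $\zeta=0$ applies equally to $\zeta=\pi i$.

We write $dd^c=\frac i2\partial\bar\partial$ and $\sq{\gamma}=\frac i2\gamma\wedge\bar\gamma$. The orbifold metric is $\omega_0=\sq{d\zeta}+\omega_1$, and $\Omega=-i\,d\zeta\wedge(\omega_2+i\omega_3)$ extends to a holomorphic volume form on $V$.

\begin{theorem}\label{thm KL}
There are an ACyl Calabi--Yau structure on $V$, asymptotic to the given hyperk\"ahler structure, and a form $\kappa$, which make $Z$ a ruled block of width less than $4$.
\end{theorem}

The metric is obtained by inserting Eguchi--Hanson spaces of small size $\sqrt\eta$. Constructions of this kind are well known \cite{Don12,KN10,JK21}, and we include the proof of the estimate we need. The new ingredient is the form $\kappa$.

A dot will denote the derivative with respect to the logarithm of the argument. For $\eta>0$ put
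\begin{gather*}
\Gamma(r)=\sqrt{r^2+\eta^2}-\eta\log\big(\sqrt{r^2+\eta^2}+\eta\big),\\
G(r)=\Gamma(r)+\eta\log r,\qquad H(r)=r-\Gamma(r).
\end{gather*}
Then $G(|\zeta|^2+|w|^2)$ is the Eguchi--Hanson potential. The function $G(r)-r=O(\eta^2/r)$ is analytic in $1/r$ at infinity, and $\Gamma$ is a smooth function of $r^2$. Moreover,
\begin{equation}\label{eq profiles}
\begin{aligned}
\ddot\Gamma&=\frac{r^2}{\sqrt{r^2+\eta^2}},\qquad 0<\dot H=r+\eta-\sqrt{r^2+\eta^2}\leq\min\{r,\eta\},\\
0<\ddot H&=\frac{\eta^2r}{r^2+\eta^2+r\sqrt{r^2+\eta^2}}\leq\frac{\eta^2r}{r^2+\eta r+\eta^2}.
\end{aligned}
\end{equation}

\subsection{The Ricci-flat metric}

The metric $\omega_1$ is real analytic. For $p\in X$ near $B$, let $n(p)$ be one quarter of Calabi's diastasis between $p$ and $\iota p$ \cite{Cal53}. Explicitly, expand an invariant local K\"ahler potential in $y,w,\bar y,\bar w$; then $n$ is the sum of the terms that are odd in both $w$ and $\bar w$. The remaining terms are even in both. Hence
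\[n=k|w|^2,\qquad\omega_1=\varpi+dd^cn,\]
where the positive function $k$ and the form $\varpi$ are smooth \emph{on $S$}. Extend $n$ to a smooth positive invariant function on $X\setminus B$. Then $\varpi=\omega_1-dd^cn$ and $\Theta=-dd^c\log n$ are smooth forms on $S$, and
\begin{equation}\label{eq omega1}
\omega_1=\varpi-n\Theta+n\sq{\partial\log n}.
\end{equation}
In Bochner's normal coordinates at a point of $B$, the involution is linear and there is a potential equal to $|y|^2+|w|^2$ plus terms of bidegree at least $(2,2)$. In these coordinates $k=1+O(|y|^2+|w|^2)$, and $\varpi$ has a potential equal to $|y|^2$ plus terms of order at least four.

Near the exceptional divisor put $\varrho=|\zeta|^2+n$ and $R=(\varrho^2+\eta^2)^{1/4}$. Extend $R$ to $V$ so that $R\asymp1$ elsewhere. Fix a small $\varrho_0>0$, and a compactly supported $2$-form $\sigma$ on the base $\C$ with non-zero integral and support far from $\pm2$. Define
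\[
\tilde\omega=\omega_0+dd^c\big[(1-\chi(\varrho/\varrho_0-1))(G(\varrho)-\varrho)\big]+c_\eta\,\ff^*\sigma,
\]
where $c_\eta$ is chosen so that $\int_V(\tilde\omega^3-\omega_0^3)=0$. For $\varrho\leq\varrho_0$ we have $\tilde\omega=\varpi+dd^cG(\varrho)$. This is smooth on $V$, because in the charts \eqref{eq charts} both $\varrho^2$ and $dd^c\log\varrho$ are smooth.

\begin{prop}\label{prop metric}
For small $\eta$ there is an ACyl Calabi--Yau structure $(\omega,\Omega)$ on $V$, asymptotic to $\omega_0$, with $|\omega-\tilde\omega|_{\tilde\omega}\lesssim\eta^{3/4}$.
\end{prop}

\begin{proof}
All H\"older norms below are taken on balls of radius $cR$, rescaled to unit size. Near the exceptional divisor, use Bochner coordinates centred at the nearest point of $B$. The expansions of $k$ and $\varpi$ show that $\tilde\omega$ and $R$ then differ from their counterparts on the product of $\C$ with the Eguchi--Hanson space by a relative error $O(R^2)$, with all derivatives. In particular $\tilde\omega$ is K\"ahler when $\varrho_0$ and $\eta$ are small.

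We claim that the compactly supported function $f_0=\omega_0^3/\tilde\omega^3-1$ is $O(\eta^2R^{-2})$. Where $\varrho\lesssim\eta$, this is the error just stated. Where $\eta\lesssim\varrho\leq\varrho_0$, the form $dd^c(G(\varrho)-\varrho)$ is $O(\eta^2R^{-4})$. Every term of $\tilde\omega^3-\omega_0^3$ contains this factor, and their sum vanishes in the model, so the sum is $O(R^2\cdot\eta^2R^{-4})$. The cut-off contributes $O(\eta^2)$. Integrating gives $c_\eta=O(\eta^2)$, and the claim follows.

Fix $\delta>0$ smaller than the square root of the first positive eigenvalue of the Laplacian of $S^1\times X$. We measure functions $\varphi$ in $C^{2,\gamma}$ with weight $R^{1/2}e^{\delta|\Re\zeta|}$, and functions $f$ in $C^{0,\gamma}$ with weight $R^{5/2}e^{\delta|\Re\zeta|}$. The operator $\Delta\varphi=\operatorname{tr}_{\tilde\omega}dd^c\varphi$ is an isomorphism from the first space onto the functions of integral zero in the second \cite{LM85}. We show that its inverse is bounded independently of $\eta$.

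By Schauder estimates it suffices to bound the weighted supremum of $\varphi$. On the Eguchi--Hanson space, with $u=R^2$, we have $\Delta g(u)=u^{-1}((u^2-\eta^2)g')'$. Hence $\Delta R^{-1/2}\leq-\frac3{16}R^{-5/2}$ there, and the same holds on $\{\varrho\leq\varrho_1\}\subset V$ with a smaller constant, for some fixed $\varrho_1$. The maximum principle bounds $R^{1/2}|\varphi|$ on this set by $C(\|\Delta\varphi\|+\sup_{\varrho=\varrho_1}|\varphi|)$. On the end the metric is a fixed product, and separation of variables gives the analogous bound in terms of the values on a fixed cross section. If the uniform estimate failed, a normalized sequence with $\eta\to0$ would therefore converge to a non-zero harmonic function on the smooth part of the orbifold. This function would decay at infinity and be $O(\varrho^{-1/4})$ near the singular set. That set has codimension four, so the singularity is removable, contradicting the maximum principle.

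The equation $(\tilde\omega+dd^c\varphi)^3=\omega_0^3$ reads $\Delta\varphi=f_0-Q(\varphi)$, where $Q$ collects the quadratic and cubic terms. Both $f_0$ and $Q(\varphi)$ have integral zero. We have $\|f_0\|\lesssim\eta^2$. Since $R\geq c\sqrt\eta$, on the ball of radius $C\eta^2$ we also have
\[\|Q(\varphi)-Q(\varphi')\|\lesssim\eta^{-5/4}(\|\varphi\|+\|\varphi'\|)\|\varphi-\varphi'\|.\]
The contraction principle gives a solution with $\|\varphi\|\lesssim\eta^2$, and so $|dd^c\varphi|\lesssim\eta^{3/4}$. By elliptic regularity all derivatives of $\varphi$ decay exponentially. Finally $\log\ff=\zeta+O(e^{-2\Re\zeta})$ on the end, so the structure is ACyl in the sense of Section 2.
\end{proof}

\subsection{The semipositive form}

Put
\[
q=|\sinh\zeta|^2,\qquad m=\sqrt{q^2+\tfrac12\eta^2(1+|\cosh\zeta|^2)},\qquad a=\frac{nm}q.
\]
The form $\nu=dd^c\log m$ is the pull-back of a smooth K\"ahler form on the base $\PP^1$, since $m$ is the length of a lift of a conic $\PP^1\to\PP^2$. Where $nq\neq0$, define
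\begin{equation}\label{eq kappa}
\kappa=\varpi+dd^c\big[\Gamma(n)+H(a)\big].
\end{equation}
Since $\log q$ is harmonic there, $dd^c\log a=\nu-\Theta$. Therefore
\begin{equation}\label{eq kappa expanded}
\begin{aligned}
\kappa&=\kappa_S+\ddot H(a)\sq{\partial\log a}+\dot H(a)\,\nu,\\
\kappa_S&=\varpi-\big(\dot\Gamma(n)+\dot H(a)\big)\Theta+\ddot\Gamma(n)\sq{\partial\log n}.
\end{aligned}
\end{equation}

\begin{prop}\label{prop kappa}
For small $\eta$, the form $\kappa$ extends smoothly to $Z$ and satisfies the conditions of Definition \ref{def ruled}, with constants depending on $\eta$.
\end{prop}

\begin{proof}
The function $\Gamma(n)$ is smooth on $S$. We first show that $\kappa_S$ is positive definite on $TS$. Near $B$,
\[
\ddot\Gamma(n)\sq{\partial\log n}=\frac{k^2}{4\sqrt{n^2+\eta^2}}\,\sq{d(w^2)+2w^2\partial\log k},
\]
the form $\varpi$ is positive on $TB$, and $0\leq\dot\Gamma+\dot H\leq n+\eta$. So $\kappa_S>0$ when $n$ and $\eta$ are small. Away from $B$ we have $\kappa_S=\omega_1+O(\eta)$ by \eqref{eq omega1}.

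Where $q\neq0$, including near $X$, the block is locally the product of the base with $X$, and $m/q$ is smooth and positive. Off $E$, formula \eqref{eq kappa expanded} shows that $\kappa>0$. On $X$ we have $a=n$, and so $\kappa|_X=\varpi+dd^cn=\omega_1$.

Near $E$ with $v=w$, and in the first chart of \eqref{eq charts}, we have $a=k'|v|^2$ with $k'$ smooth and positive. Hence $\kappa$ is smooth there. Let $z$ be a coordinate on the base. By \eqref{eq profiles} and \eqref{eq kappa expanded}, locally
\[|\cdot|_\kappa^2\gtrsim|dy|^2+|dv+v\,\partial\log k'|^2+|v|^2|dz|^2.\]
This gives positivity for $v\neq0$, and \eqref{eq kappa lower} for small $v$. All three terms of \eqref{eq kappa expanded} restrict to zero on the lines.

The remaining points have $v'=0$, where $v'$ is as in \eqref{eq charts} near $B$ and $v'=\zeta$ away from $B$. There $1/a=k''|v'|^2$ with $k''$ smooth and positive, and $H(a)-\eta\log a$ is analytic in $1/a$. So $\kappa$ extends smoothly. At $v'=0$ it is at least $\kappa_S+\frac12\eta^2k''\sq{dv'}$, which is positive definite.
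\end{proof}

The width is governed by the following model computation.

\begin{lemma}\label{lem model}
Let $\eta=1$. On the Eguchi--Hanson space put $n=|w|^2$, $q=|\zeta|^2$, $m=\sqrt{q^2+1}$ and $a=nm/q$. Then the trace of $dd^c[\Gamma(n)+H(a)]$ with respect to $dd^cG(n+q)$ is at most $119/30$.
\end{lemma}

\begin{proof}
Put $\varrho=n+q$, $u=\sqrt{\varrho^2+1}$, $p=n/\varrho$, $p'=q/\varrho$, $\gamma_1=\partial\log n$ and $\gamma_2=\partial\log q$. The metric is
\[\frac{\varrho^2}u\sq{p\gamma_1+p'\gamma_2}+upp'\sq{\gamma_1-\gamma_2},\]
so that
\[\operatorname{tr}\sq{c_1\gamma_1+c_2\gamma_2}=(c_1+c_2)^2\frac u{\varrho^2}+\frac{(p'c_1-pc_2)^2}{upp'}.\]
The form in question is
\[\ddot\Gamma(n)\sq{\gamma_1}+\ddot H(a)\sq{\gamma_1-m^{-2}\gamma_2}+\dot H(a)\frac{2q^2}{m^4}\sq{\gamma_2}.\]
Denote the traces of the three terms by $T_1,T_2,T_3$.

Since $pu\leq\sqrt{n^2+1}$ and $q/u\leq p'$,
\[T_1=\frac{p^2u+nq/u}{\sqrt{n^2+1}}\leq p+p'=1.\]
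Next, $u/\varrho^2\leq m/q^2$ and $u\geq m\geq1$. Using \eqref{eq profiles},
\[
T_2=\ddot H(a)\Big(\frac{q^4u}{m^4\varrho^2}+\frac m{au}\big(1+a/m^3\big)^2\Big)
\leq\frac a{1+a+a^2}\cdot\frac{q^2}{m^3}+\frac{(1+a)^2}{1+a+a^2}\leq\frac13\cdot\frac25+\frac43.
\]
Finally, $p'u\leq m$ and $\dot H(a)p'\leq\min\{p',pm\}\leq m/2$. Hence
\[
T_3=\frac{2\dot H(a)}{m^4}\Big(p'^2u+\frac{nq}u\Big)\leq\frac{m^2+2q}{m^4}=\Big(\frac{1+q}{1+q^2}\Big)^2\leq\frac32.
\]
The three bounds add up to $119/30$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm KL}]
By Propositions \ref{prop metric} and \ref{prop kappa} it suffices to prove the following. Along any sequence of points of $V$, with $\eta\to0$, the largest eigenvalue of $\kappa$ with respect to $\tilde\omega$ has upper limit at most $119/30$. By continuity we may assume that $nq\neq0$ at these points. Passing to a subsequence, there are three cases. In the first two, $\tilde\omega=\omega_0+o(1)$, and we use $\omega_0$ to measure forms. We also use that $n\sq{\partial\log n}$ is bounded, and that $\dot\Gamma(n)+\dot H(a)=n+O(\eta)$.

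Suppose $q/\eta\to\infty$. Then $a/n\to1$, and both $\eta\nu$ and $\eta|\partial\log(m/q)|^2$ tend to zero. Since $\ddot\Gamma(n)+\ddot H(n)=n$ and $\ddot H\leq\eta$, comparison of \eqref{eq kappa expanded} with \eqref{eq omega1} gives $\kappa=\omega_1+o(1)$.

Suppose $q/\eta$ is bounded and $n/\eta\to\infty$. Then $\ddot\Gamma(n)/n\to1$, so $\kappa_S=\omega_1+o(1)$. Next,
\[\ddot H(a)|\partial\log a|^2\lesssim\frac{\eta q}n\Big(\frac1n+\frac1q\Big)\to0.\]
With $\bar q=q/\eta$, the last term of \eqref{eq kappa expanded} is at most $\eta\nu=\big(2\bar q(1+\bar q^2)^{-2}+o(1)\big)\sq{d\zeta}$. Hence $\kappa\leq(1+o(1))\,\omega_0$.

Suppose $q/\eta$ and $n/\eta$ are both bounded. Rescale the Bochner coordinates and $\zeta$ by $\eta^{-1/2}$. In the charts \eqref{eq charts}, the forms $\tilde\omega/\eta$ and $\kappa/\eta$ converge smoothly on compact sets to the two forms of Lemma \ref{lem model}, each with $\sq{dy}$ added. The lemma completes the proof.
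\end{proof}

\section{Associative cycles in twisted connected sums}

Let $Z_\pm$ be a matching pair of ruled blocks of widths $M_\pm$, and assume that $B_+$ and $B_-$ are transverse in $X$. Let $D$ be the distance function of Section 2.2 for the union of the spheres $P^0_x$. The local geometry of $(Y_T,\psi_{T,L})$ and of these spheres is bounded independently of $T$.

\begin{prop}\label{prop form}
Suppose that $M_+M_-<16L^2$. For large $T$ there is a closed $3$-form $\alpha$ on $Y_T$, bounded in each $C^k$ independently of $T$, with the following properties. It vanishes to second order along each $P^0_x$, it pairs to zero with each line class, and
\begin{equation}\label{eq positivity}
\alpha(\xi)\geq cT^{-2}D(\xi)^2
\end{equation}
for all $\psi_{T,L}$-associative planes $\xi$.
\end{prop}

\begin{proof}
\emph{Step 1: the cohomology class.} By hypothesis there are $a_\pm>0$ with $a_\mp>a_\pm M_\pm/(4L)$. On $S^1\times V_\pm$ put
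\[\alpha_\pm=a_\pm\,d\theta_\pm\wedge\kappa_\pm+a_\mp\Re\Omega_\pm.\]
By Proposition \ref{prop pointwise}, $\alpha_\pm\gtrsim\fe$ on associative planes. The limits of $\alpha_+$ and $\alpha_-$ on the neck both have the form
\begin{equation}\label{eq alpha middle}
a_+\,d\theta\wedge\omega_1+a_-\,ds\wedge\omega_2+z\,dt\wedge\omega_3,
\end{equation}
with $z=a_-$ and $z=a_+$ respectively. This form remains closed when $z$ is a function of $t$. In the coframe \eqref{eq coframe} its coefficients are $(a_+/A_+,a_-/A_-,z)$. By Lemma \ref{lem cone}, for each $t$ the values of $z$ for which this triple lies in $\mathcal C$ form a non-empty open interval. The interval contains $a_-$ for $t\leq T-\frac12$ and $a_+$ for $t\geq T+\frac12$. A partition of unity gives a smooth function $z$ of $t-T$ with values in these intervals, equal to $a_-$ near and before $T-1$, and to $a_+$ near and after $T+1$.

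Let $\alpha^0$ be the closed form which equals the truncation of $\alpha_\pm$ on $\{t_\pm\leq T-1\}$ and \eqref{eq alpha middle} in between. It vanishes to second order along each $P^0_x$. It pulls back to zero on each of the three pieces of the cycle defining $\beta_{ij}$, so $[\alpha^0]\cdot\beta_{ij}=0$.

\emph{Step 2: an exact correction.} Choose smooth maps $\Phi_\pm\colon X\to\R^k$ with $|\Phi_\pm|\asymp\operatorname{dist}(\cdot,B_\pm)$. Extend both maps to both blocks, so that they are constant on lines and depend only on the $X$-coordinate on the ends. Put $F_\pm=|\Phi_\pm|^2$ and $F=F_++F_-$. Note that $\Phi_\pm$ vanishes on $E_\pm$. For a small constant $\epsilon>0$ define, on $V_\pm$,
\[h_\pm=\frac\epsilon T\Big(\frac{N(t_\pm)}{2T}\,F-\chi_{t_0}(t_\pm)\,F_\pm\Big).\]
On the overlap of the two halves $N(t_+)+N(t_-)=2T$, so $h_++h_-=0$ there. The $2$-forms $h_\pm\,d\theta_\pm\wedge ds_\pm$ therefore define a smooth $2$-form $\gamma$ on $Y_T$. It vanishes to second order along each $P^0_x$. Put
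\[\alpha=\alpha^0-d\gamma.\]
It remains to prove \eqref{eq positivity}.

\emph{Step 3: the estimate on the two halves.} On $\{t_+\leq T-2\}$ the structure is \eqref{eq phi L}, and
\[
-d\gamma=\frac\epsilon T\Big(\frac F{2T}\,\fv+\frac N{2T}\,d\theta\wedge dF\wedge ds-\chi_{t_0}'F_+\,\fv-\chi_{t_0}\,d\theta\wedge dF_+\wedge ds\Big).
\]
We evaluate on an associative plane and apply Lemma \ref{lem control}. By (iii), the first term in the bracket is at least $cF/T-C\fe$. The form $N\,ds/T$ is bounded, so by (i) the second and fourth terms are $O(\sqrt{F\fe})$. By (ii), the third is $O(\fe)$. Hence
\[
\alpha\geq(c-C\epsilon)\,\fe+c\epsilon\,\frac F{T^2}-C\epsilon\,\sqrt\fe\,\frac{\sqrt F}T.
\]
We fix $\epsilon$ so small, independently of $T$, that this gives
\begin{equation}\label{eq key}
\alpha\gtrsim\fe+F/T^2.
\end{equation}

Next, $D^2\lesssim\fe+F$. Indeed, over a compact subset of $V_+$, the quantity $\fe+F$ is small only near a line $\ell_x$ with $x\in B_+\cap B_-$. Take coordinates as in \eqref{eq kappa lower} with $\ell_x=\{v=y=0\}$. Then $\fe$ controls $|v|^2$ and the squares of $dv$ and $dy$ on $\xi$. By transversality, $|y|^2\lesssim F_-+|v|^2$. On the end, $\fe$ controls the squared projection of $\xi$ to $TX$, and $F\asymp\operatorname{dist}(\cdot,B_+\cap B_-)^2$ by transversality (or $F\asymp1$ if the intersection is empty). In both cases the orientations agree, because $\xi$ and $P_x^0$ are associative. So \eqref{eq positivity} holds on this half, and by symmetry on the other.

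\emph{Step 4: the estimate for $|t-T|\leq2$.} First use the $G_2$-structure \eqref{eq middle} and the form \eqref{eq alpha middle} on the whole of this region. By the choice of $z$, this form is $\gtrsim\tau^2$. The argument of Step 3 applies with $\tau^2$ in place of $\fe$, and gives \eqref{eq positivity}. The actual forms $\psi_{T,L}$ and $\alpha^0$ differ from these by forms which vanish to second order along the spheres and are $O(e^{-\delta T})$ in $C^2$. By \eqref{eq second order} and Lemma \ref{lem stability}, the estimate survives for large $T$.
\end{proof}

The same form shows that the spheres are rigid, with a polynomial estimate.

\begin{prop}\label{prop rigid}
In the situation of Proposition \ref{prop form}, the Fueter operator $\mathbf D$ of $P^0_x$ is invertible, and $\|u\|_{C^{2,1/2}}\lesssim T^{5/2}\|\mathbf Du\|_{C^{1,1/2}}$.
\end{prop}

\begin{proof}
For a small normal vector field $u$ and a $G_2$-structure $\psi$, let $\mathfrak F(u,\psi)$ be the normal part of the covector $\iota_\bullet\psi$, evaluated on the graph of $u$. It vanishes precisely when the graph is associative. The linearization of $\mathfrak F(\cdot,\psi_{T,L})$ at zero is $\mathbf D$. This is an operator of Dirac type on a closed $3$-manifold, so it has index zero.

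Fix $u$ and write $|u|_1=|u|+|\nabla u|$. Let $\xi_r$ be a tangent plane of the graph of $ru$, with $r>0$ small. Then $D(\xi_r)\asymp r|u|_1$, and $\xi_r$ lies within $Cr|\mathbf Du|+O(r^2)$ of an associative plane. By \eqref{eq second order} and \eqref{eq positivity},
\[\alpha(\xi_r)\geq r^2\big(cT^{-2}|u|_1^2-C|\mathbf Du|\,|u|_1\big)+O(r^3).\]
The integral of $\alpha$ over the graph is zero by Stokes' theorem. Letting $r\to0$ gives $\|u\|_{W^{1,2}}\lesssim T^2\|\mathbf Du\|_{L^2}$. Thus $\mathbf D$ is injective, hence invertible. Since $P_x^0$ has volume $O(T)$, the H\"older bound follows from local Schauder estimates.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm main}
Let $Z_\pm$ be a matching pair of ruled blocks with $B_+$ transverse to $B_-$, and let $L\geq1$ satisfy $M_+M_-<16L^2$. There is $T_0$ such that the following hold for every $T\geq T_0$ and every smooth $G_2$-structure $\psi$ on $Y_T$ with $\|\psi-\psi_{T,L}\|_{C^4}\leq T^{-6}$.
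\begin{enumerate}
\item[(i)] There are disjoint embedded rigid associative $3$-spheres $P_x$, one for each $x\in B_+\cap B_-$, with $[P_x]=\beta_{ij}$ for $x\in B_+^i\cap B_-^j$.
\item[(ii)] There is a closed $3$-form $\alpha$ which pairs to zero with all line classes, is non-negative on all associative planes, and vanishes on an associative plane if and only if it is a tangent plane of some $P_x$.
\item[(iii)] Every associative cycle whose class lies in the real span of the line classes is equal to $\sum_xk_xP_x$ with $k_x\geq0$. If the cycle is integral, then the $k_x$ are integers.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $\mathfrak F(\cdot,\psi)\colon C^{2,1/2}\to C^{1,1/2}$ has a uniformly Lipschitz derivative near zero. At zero, its value is $O(T^{-6})$ and its derivative is $\mathbf D+O(T^{-6})$. By Proposition \ref{prop rigid} and the contraction principle, it has a zero $u_x$ with $\|u_x\|_{C^{2,1/2}}\lesssim T^{-7/2}$, at which its derivative is invertible. By elliptic regularity $u_x$ is smooth. Let $P_x$ be its graph. This proves (i).

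Extend the $u_x$ over disjoint tubular neighbourhoods to obtain a diffeomorphism $\Xi$ of $Y_T$ which is isotopic to the identity, is within $O(T^{-7/2})$ of it in $C^2$, and maps $P_x^0$ to $P_x$. The spheres $P^0_x$ are associative for $\Xi^*\psi$, and $\|\Xi^*\psi-\psi_{T,L}\|_{C^1}\lesssim T^{-7/2}$. By Lemma \ref{lem stability}, the form of Proposition \ref{prop form} satisfies \eqref{eq positivity} for $\Xi^*\psi$, with a smaller constant. Its push-forward by $\Xi$ has the properties in (ii).

Let $S$ be as in (iii). Then $\int\alpha(\xi)\,d\|S\|=[\alpha]\cdot[S]=0$. By (ii), $S$ is supported in the union of the $P_x$, and its orienting plane is their oriented tangent plane. The constancy theorem \cite[4.1.31]{Fed69} gives $S=\sum_xk_xP_x$ with $k_x\geq0$.
\end{proof}

\begin{cor}\label{cor torsion free}
If $M_+M_-<16$, then for large $T$ the conclusions of Theorem \ref{thm main} hold for the torsion-free $G_2$-structure $\phi_T$, and for all $G_2$-structures in a neighbourhood of it. If moreover $B_\pm$ are connected and $\beta$ is the line class, then for every $k\geq1$ the associative integral cycles in $k\beta$ are in bijection with $\operatorname{Sym}^k(B_+\cap B_-)$.
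\end{cor}

\begin{proof}
Take $L=1$ and apply Theorem \ref{thm Kovalev}. For the second statement, intersecting with $X$ shows that $\sum_xk_x=k$.
\end{proof}

By Theorem \ref{thm KL}, this applies to every matching pair of Kovalev--Lee blocks with transverse fixed curves, for suitable ACyl metrics. Here is an explicit case.

\begin{theorem}\label{thm example}
There is a compact simply connected $7$-manifold with holonomy $G_2$ containing an embedded rigid associative $3$-sphere $P$ with the following property. For every integer $k\geq1$, the only associative cycle homologous to $kP$ is $kP$. This holds on an open set of torsion-free $G_2$-structures.
\end{theorem}

\begin{proof}
Let $X$ be the $K3$ surface
\[y^2=1+z^4+w^4+\tfrac12z^4w^4,\]
a double cover of $\PP^1\times\PP^1$ branched along a smooth curve of bidegree $(4,4)$. Let $\iota_+$ be complex conjugation, let $g(z,w,y)=(iz,iw,y)$, and put $\iota_-=g\circ\iota_+$. Let $\omega_3$ be the Ricci-flat K\"ahler form in the class pulled back from $\mathcal O(1,1)$. Let $\omega_1+i\omega_2$ be the positive multiple of $dz\wedge dw/y$ that makes the triple hyperk\"ahler. By uniqueness of $\omega_3$,
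\[
\iota_+^*(\omega_1,\omega_2,\omega_3)=(\omega_1,-\omega_2,-\omega_3),\qquad\iota_-^*(\omega_1,\omega_2,\omega_3)=(-\omega_1,\omega_2,-\omega_3).
\]
Apply Theorem \ref{thm KL} to $\iota_+$ with the triple $(\omega_1,\omega_2,\omega_3)$, and to $\iota_-$ with the triple $(\omega_2,\omega_1,-\omega_3)$. This gives a matching pair with $M_+M_-<16$. Both $V_\pm$ are simply connected, because the infinite dihedral group acting on $\C\times X$ is generated by elements with fixed points. So $Y_T$ is simply connected by van Kampen's theorem, and $\phi_T$ has holonomy $G_2$ \cite[Proposition 10.2.2]{Joy00}.

The curve $B_+$ is the real locus of $X$. It consists of two tori, distinguished by the sign of $y$. After replacing $(z,w)$ by $e^{i\pi/4}(z,w)$, the curve $B_-$ becomes the real locus of
\[y^2=(1-z^4)(1-w^4)-\tfrac12z^4w^4.\]
The right-hand side is non-negative on two disjoint discs in $\R\PP^1\times\R\PP^1$, centred at $(0,0)$ and $(\infty,\infty)$. So $B_-$ consists of two spheres. A point of $B_+\cap B_-$ is fixed by $g$, and the fixed points of $g$ are the four real points over $(0,0)$ and $(\infty,\infty)$. At each of them the two tangent planes are $\R^2$ and $e^{\pm i\pi/4}\R^2$ in $\C^2$, which are transverse. Hence each torus $B^i_+$ meets each sphere $B^j_-$ transversely in exactly one point. Denote the resulting associative spheres by $P_{ij}$.

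Let $\Delta_+^i\subset V_+$ be the exceptional divisor over $\{\zeta=0\}\times B_+^i$, regarded as a $4$-cycle in $Y_T$, and define $\Delta_-^j$ likewise. In the first chart of \eqref{eq charts} a line meets the exceptional divisor once, transversely. So, with suitable orientations, $\Delta_+^a\cdot P_{ij}=\delta_{ai}$ and $\Delta_-^b\cdot P_{ij}=\delta_{bj}$. Put $P=P_{11}$. By Corollary \ref{cor torsion free}, an associative cycle homologous to $kP$ equals $\sum k_{ij}P_{ij}$ with $k_{ij}\geq0$. Intersecting with $\Delta^2_+$ and $\Delta^2_-$ gives $k_{12}=k_{21}=k_{22}=0$, and intersecting with $\Delta^1_+$ gives $k_{11}=k$.
\end{proof}

Joyce's theory \cite{Joy18} concerns closed $4$-forms $\psi$ tamed by closed $3$-forms in a fixed cohomology class. In that setting the hypothesis on the widths can be removed.

\begin{theorem}\label{thm tamed}
Let $Z_\pm$ be any matching pair of ruled blocks with $B_+$ transverse to $B_-$. For large $T$, the $4$-form $*\phi_T$ can be joined, through closed $G_2$ $4$-forms each tamed by a closed $3$-form in the class $[\phi_T]$, to one for which the conclusions of Theorem \ref{thm main} hold.
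\end{theorem}

\begin{proof}
Fix $L_0\geq1$ with $M_+M_-<16L_0^2$. For large $T$, the segment from $*\phi_T$ to $\psi_{T,1}$ consists of closed $G_2$ $4$-forms tamed by $\phi_T$. We continue along $\psi_{T,L}$ for $1\leq L\leq L_0$, and must find taming forms in the class $[\hat\phi_T]$.

In the notation of the proof of Proposition \ref{prop pointwise}, the form $d\theta\wedge\omega+\Re\Omega$ takes the value $\lambda^2/L+1-\lambda^2\geq1/L$ on $\psi_L$-associative planes. So $\hat\phi_T\geq1/(2L_0)$ on $\psi_{T,L}$-associative planes over the region $|t-T|\geq\frac12$, which includes both ends of $Y_T$.

For $|t-T|\leq1$ put $c_1=1/A_+$, $c_2=1/A_-$ and $z=\max\{c_1,c_2\}$. Then $c_1,c_2\geq1/L$, and $z=1$ for $|t-T|\geq\frac12$. The form $\hat\phi_T+(z-1)\,dt\wedge\omega_3$ is the sum of $1/L$ times the $3$-form of the structure \eqref{eq middle} and of
\[
(c_1-\tfrac1L)\,e^1\wedge\omega_1+(c_2-\tfrac1L)\,e^2\wedge\omega_2+(z-\tfrac1L)\,e^3\wedge\omega_3.
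\]
The latter is non-negative on associative planes by Lemma \ref{lem cone}. After smoothing $z$ slightly, we obtain a closed form that is at least $1/(2L_0)$ on all associative planes. Add to it $f(t)\,dt\wedge\omega_3$, where $f=O(1/T)$ is supported in $[T/2,T-3]$ and $\int f=\int(1-z)$. The result lies in $[\hat\phi_T]$, and still tames $\psi_{T,L}$ for large $T$. Theorem \ref{thm main} applies to the end point $\psi_{T,L_0}$.
\end{proof}

In particular, Theorem \ref{thm tamed} applies to the twisted connected sums of the Fano blocks in Example \ref{eg Fano}. If $|-K_{W_+}|$ has no base points, transversality can be arranged without changing the matching: varying the pencil through $X$ moves $B_+$ in a base point free linear system, and Sard's theorem applies.

\begin{remark}
In the situation of Corollary \ref{cor torsion free}, the forms $\alpha+\epsilon\phi_T$ with $\epsilon>0$ all tame $*\phi_T$. There is $c_0>0$, depending on $T$, such that every associative integral cycle $S$ not of the form $\sum k_xP_x$ has $[\alpha]\cdot[S]\geq c_0$. Indeed, if $S$ is supported in a fixed tubular neighbourhood of the spheres, then its class lies in their span and Theorem \ref{thm main} applies. Otherwise the monotonicity formula gives $S$ a definite amount of mass in a region where $\alpha$ is bounded below. So, for small $\epsilon$, the spheres $P_x$ are exactly the non-zero associative integral cycles of least area with respect to $\alpha+\epsilon\phi_T$, provided $B_+\cap B_-$ is non-empty. The count in the classes of least area is the part of Joyce's superpotential that is expected to be a deformation invariant by itself \cite[Section 1]{Joy18}.
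\end{remark}

\begin{remark}
The cross section of $S^1\times V_\pm$ is $T^2\times X$, and the holomorphic tori $T^2\times\{x\}$ form a Morse--Bott family parametrized by $X$. The symplectic form of \cite{Ber25} on this family is a multiple of $\omega_3$. The asymptotic limit maps of the two families of solid tori are the inclusions of the $\omega_3$-Lagrangian surfaces $B_\pm\subset X$. Thus, in the line classes, Theorem \ref{thm main} identifies the generators of the conjectural associative Floer complex of $Y_T$ with those of the Lagrangian Floer complex of $(B_+,B_-)$. It also shows that no singular associative, and no associative near a multiple cover, is left out of this correspondence. The comparison of orientations and differentials, which would complete the Atiyah--Floer statement suggested in \cite{Ber25}, remains open.
\end{remark}

\end{document}
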